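\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\def\eps{\varepsilon}
\def\D{\Delta}
\def\tO{\widetilde O}
\def\tV{\widetilde V}
\def\cE{\mathcal E}
\def\one{\mathbf 1}
\title[The total colouring conjecture for large maximum degree]{Proof of the total colouring conjecture for graphs of large maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, for all sufficiently large $\D$, the vertices and edges of every graph of maximum degree $\D$ can be coloured with $\D+2$ colours so that adjacent or incident elements receive different colours. The number of vertices is arbitrary, and the bound is best possible. This confirms a conjecture of Behzad and Vizing from the 1960s for all but finitely many values of $\D$.
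\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and results}
A \emph{total colouring} of a graph $G$ assigns colours to its vertices and edges so that adjacent vertices, adjacent edges, and an edge and each of its endvertices all receive different colours. The least number of colours needed is denoted by $\chi''(G)$. Behzad~\cite{Beh} and Vizing~\cite{Viz} conjectured that $\chi''(G)\le\D(G)+2$ for every simple graph $G$. We prove this whenever the maximum degree is large.

\begin{thm}\label{main}
There exists $\D_0\in\mathbb N$ such that every graph $G$ of maximum degree $\D\ge\D_0$ satisfies $\chi''(G)\le\D+2$.
\end{thm}

The bound is attained by $K_{\D,\D}$. As $\chi''(G)\ge\D+1$ always holds, only two values are possible. We do not compute $\D_0$, and the proof says nothing about small degrees.

The conjecture is known for $\D\le5$ (see Kostochka~\cite{Kos}), and Kilakos and Reed~\cite{KR} proved its fractional version. For large $\D$, Molloy and Reed~\cite{MR} showed that $\chi''(G)\le\D+10^{26}$. Exact results for large $\D$ have mostly concerned special classes, in particular very dense graphs, where the problem is close to that of finding $1$-factorizations. For graphs on $n$ vertices, Hilton and Hind~\cite{HH} settled the case $\D\ge3n/4$. For large $n$, Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{III,Mem} proved the $1$-factorization conjecture. Recently Chen, Folz and Shan proved the overfull conjecture~\cite{CFS1}, as well as the total colouring conjecture for $\D\ge(n-1)/2$~\cite{CFS2}, again for large $n$. Theorem~\ref{main} assumes no relation between $n$ and $\D$.

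\subsection{Overall structure of the argument}
We may assume that $G$ is $\D$-regular. We distinguish three kinds of regions:
\begin{itemize}
\item[(i)] parts of $G$ which are close to $K_{\D+1}$;
\item[(ii)] parts of $G$ which are close to $K_{\D,\D}$;
\item[(iii)] the rest of $G$.
\end{itemize}
The first two shapes are also the extremal cases in~\cite{III}. Here they are local, and $G$ may contain any number of each. We call them spots and colour them last.

To deal with (iii), we set aside a sparse reserve and colour the other edges by Vizing's theorem. Call a colour missing at a vertex a hole. Each vertex now has one hole. We show that the reserve can still be coloured if each vertex ends up with at most two holes and a small, well spread proportion have just one. One hole at each vertex will be its vertex colour. So we can afford slightly less than one surplus hole per vertex.

A vertex $v$ can be given the colour $a$ by uncolouring its edge of colour $a$, which creates one surplus hole. We therefore have to dispose of the initial holes and make a small further saving. Most initial holes are cancelled in pairs or turned into vertex colours. The saving comes from giving the same colour to non-adjacent vertices which are joined by a walk of length three, as their two surplus holes can be cancelled. This is possible everywhere outside the spots.

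At first all these cancellations are only planned, along short random walks in $G$. We then convert the plan into a flow for each colour, and the flows into disjoint alternating paths through the reserve. This conversion needs no expansion of $G$.

\subsection{Earlier ideas and organization of the paper}
The separation of dense spots, the use of repeated colours in neighbourhoods and the special treatment of vertices with many neighbours in a spot are due to Reed and to Molloy and Reed (see~\cite{MR,book}). Lemma~\ref{equalize} is the argument for nearly equitable colourings of Hilton and de Werra~\cite{HW}. The halving step in Lemma~\ref{complete} follows Perkovi\'c and Reed~\cite{PR}. Sparsification by repeated halving, based on the work of Marcus, Spielman and Srivastava~\cite{MSS}, appears for instance in~\cite{HO}.

Section~\ref{state} reduces Theorem~\ref{main} to Lemmas~\ref{outer} and~\ref{inner}, and Section~\ref{tools} collects some tools. Lemma~\ref{outer} is proved in Sections~\ref{start}--\ref{move}, and Lemma~\ref{inner} in Section~\ref{spots}.

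\section{Notation}
Every graph of maximum degree $\D$ is contained in a $\D$-regular graph. So from now on $G$ is a finite simple $\D$-regular graph on $V$, and $\D$ is large. All implied constants are absolute, and $\tO(x)$ means $O(x\log^C\D)$ for an absolute constant $C$. We ignore rounding where it does not matter. Put
\[
\lambda:=\log^{10}\D,\quad \beta:=\lambda^{-1},\quad \tau:=\lambda^{-2},\quad \eps:=\lambda^{-10},\quad \delta:=\eps^4,\quad \eta:=\D^{-1/20}.
\]
For a function $h$ and a set $Z$, let $h(Z):=\sum_{z\in Z}h(z)$. A \emph{hole} of an edge colouring is a pair $(v,a)$ such that no edge at $v$ has colour $a$.

Let $P$ be the transition matrix of the random walk on $G$, and let $\tV:=V\times\{0,1\}$. A walk on $V$ is \emph{lifted} to $\tV$ by changing the second coordinate at each step. For a symmetric stochastic matrix $M$ on $V$, a function $\psi$ on $\tV$ and a set $U\subseteq\tV$, put
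\[
\cE_M(\psi):=\sum_{u,v}M(u,v)\bigl(\psi(u,0)-\psi(v,1)\bigr)^2,\qquad \partial_M(U):=\cE_M(\one_U),\qquad \partial:=\partial_P.
\]
We always write $U=(Z\times\{0\})\cup(Y\times\{1\})$. Since $\partial(U)=\sum_u|\one_Z(u)-P(u,Y)|$, every function $h$ on $V$ satisfies
\begin{equation}\label{shift}
|h(Z)-(Ph)(Y)|\le\|h\|_\infty\,\partial(U),
\end{equation}
and the same holds with $Z$ and $Y$ exchanged.

An event holds \emph{with very high probability} (wvhp) if it fails with probability $\exp(-\Omega(\log^2\D))$. Unless we say otherwise, each property required of a random experiment depends on $\D^{O(1)}$ independent choices, and each choice affects $\D^{O(1)}$ properties. If each property holds wvhp, the Lov\'asz local lemma provides an outcome which has all of them. We fix such an outcome before starting the next experiment.

\section{Statements of the main lemmas}\label{state}

\subsection{Spots}
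\begin{lemma}\label{spotlemma}
There are disjoint subsets of $V$, called \emph{spots}, with the following properties. Each spot $S$ is either \emph{complete}, with a single \emph{side} $A=A'=S$, or \emph{bipartite}, and partitioned into two sides $A,A'$. Let $T$ be the union of the spots and $W:=V\setminus T$. For every side $A$, with opposite side $A'$:
\begin{itemize}
\item[(S1)] $|A|=(1\pm O(\lambda^{-9}))\D$, each $v\in A$ has $e_v:=|N(v)\setminus A'|\le2\beta\D$, and $b(A):=\sum_{v\in A}e_v=O(\lambda^{-9}\D^2)$;
\item[(S2)] each $v\in W$ has at least $\beta\D/2$ non-neighbours in $A$.
\end{itemize}
Moreover,
\begin{itemize}
\item[(S3)] each $v\in W$ satisfies $P^3(v,N(v))\le1-\eps$.
\end{itemize}
\end{lemma}
\begin{proof}
Call $(I,J)$ a \emph{block} if $|I|,|J|=(1\pm2\eps)\D$ and $\sum_{v\in J}|N(v)\cap I|\ge(1-2\eps)\D^2$. This is symmetric in $I$ and $J$. Suppose that $P^3(v,N(v))>1-\eps$. Then $p:=P\one_{N(v)}$ satisfies $\sum p=\D$ and $\sum p(1-p)\le\eps\D$. So $(N(v),\{p\ge1/2\})$ is a block.

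In a block, the neighbourhood of a vertex of $J$ differs from $I$ in $O(\eps\D)$ vertices on average. So if two blocks satisfy $|J_1\cap J_2|\ge\D/2$, then $I_1$ and $I_2$ are \emph{close}, that is, they differ in $O(\eps\D)$ vertices. It follows that $J_1$ and $J_2$ are close too.

Let $\hat J$ be the set of vertices with at least $(1-\beta)\D$ neighbours in $I$, and define $\hat I$ similarly. These sets differ from $J$ and $I$ in $O(\eps\D/\beta)$ vertices. If $\hat I_1\cap\hat I_2\ne\emptyset$, then $|J_1\cap J_2|\ge\D/2$. Take a maximal family of blocks whose sets $\hat I\cup\hat J$ are disjoint, and let these sets be the spots. If $\hat I\cap\hat J=\emptyset$, the spot is bipartite with sides $\hat I,\hat J$. Otherwise $I$ and $J$ are close, and the spot is complete. Now (S1) and (S2) are immediate. If $v$ violates (S3), then by maximality $N(v)$ is close to one of the two sets of a chosen block, and so $v\in T$.
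\end{proof}

An edge joining a side $A$ to $A'$ is \emph{interior}, and all other edges of $G$ are \emph{outer}. A vertex of $W$ is \emph{big for $A$} if it has at least $\tau\D$ neighbours in $A$. There are $O(\lambda^{-7}\D)$ such vertices for each side. Let $W_0$ be the set of vertices in $W$ which are big for no side.

Given a proper colouring of some of the outer edges, let $\alpha_a(A)$ be the number of vertices in $A$ which lie on an outer edge of colour $a$. The \emph{defect} of $a$ at a bipartite spot is
\[
d_a:=(|A|-\alpha_a(A))-(|A'|-\alpha_a(A')).
\]
At a complete spot $S$, the defect $d_a\in\{0,1\}$ is the parity of $|S|-\alpha_a(S)$. If all outer edges are coloured and there are $\D+2$ colours, then counting degrees gives
\begin{equation}\label{sumd}
\sum_ad_a=2(|A|-|A'|)\ \text{ at a bipartite spot},\qquad \sum_ad_a\text{ is even at a complete spot}.
\end{equation}
A spot is \emph{rich} if $\sum_a|d_a|\ge\tau\D/2$, and \emph{poor} otherwise.

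\subsection{The two parts of the proof}
\begin{lemma}\label{outer}
The outer edges and the vertices of $W$ have a proper total colouring with $\D+2$ colours such that the following hold for all sides $A$ and colours $a$.
\begin{itemize}
\item[(O1)] $\alpha_a(A)=O(b(A)/\D+\D^{9/10})$.
\item[(O2)] The vertices which are big for $A$ have distinct colours. The other vertices of $W$ with colour $a$ send at most $\beta\D/10$ edges to $A$.
\item[(O3)] At each spot, the positive parts of the defects sum to at most $1.01\D$, as do the negative parts. Moreover, $\sum_{a:|d_a|>6}|d_a|=O(\lambda^{-4}\D)$.
\item[(O4)] Some set $T_1$ with $O(\tau\D)$ vertices in each spot meets every outer edge whose endvertices both lie in poor spots.
\end{itemize}
\end{lemma}

\begin{lemma}\label{inner}
Every colouring as in Lemma~\ref{outer} extends to a total colouring of $G$ with the same $\D+2$ colours.
\end{lemma}

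Together these two lemmas imply Theorem~\ref{main}.

\section{Useful results}\label{tools}

\subsection{Concentration}
We use Bernstein's inequality for martingales in a Euclidean space of any dimension (Pinelis~\cite{Pin}).

\begin{thm}\label{bern}
Let $X_1,X_2,\dots$ be a finite adapted sequence of random vectors such that $\|X_i\|_2\le b$ and $\sum_i\mathbb E(\|X_i\|_2^2\mid\text{past})\le v$ always hold. Then
\[
\mathbb P\Bigl(\Bigl\|\sum_i\bigl(X_i-\mathbb E(X_i\mid\text{past})\bigr)\Bigr\|_2\ge x\Bigr)\le2\exp\bigl(-\Omega(x^2/(v+bx))\bigr).
\]
\end{thm}

In particular, a sum of independent variables in $[0,b]$ with mean $\mu$ is wvhp at most $2\mu+O(b\log^2\D)$.

Most of our experiments are of two kinds. In both, we have a set of objects with a symmetric \emph{conflict} relation. In a \emph{proposal round}, each of a sequence of independent trials proposes at most one object. A proposal is \emph{accepted} if it conflicts with no earlier proposal.

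\begin{prop}\label{accept}
Give the objects weights in $[0,1]$. Suppose that the expected proposed weight is at most $m$, where $m\ge\D^{1/100}$, and that each object conflicts with $\tO(1)$ proposals in expectation. Let $E$ be the expected proposed weight when each proposal is counted once for every earlier proposal which conflicts with it. With probability at least $1-\exp(-m^{1/4})$, the proposed weight is within $m^{2/3}$ of its mean and the rejected weight is at most $E+m^{2/3}$.
\end{prop}
\begin{proof}
Apply Theorem~\ref{bern} to the proposed and to the rejected weight. The conditional means of the latter sum to at most $\sum_jh_j$, where $h_j$ is the expected weight of later proposals in conflict with the outcome of trial $j$. The $h_j$ are independent and $\tO(1)$, and their sum has mean $E=\tO(m)$. So Theorem~\ref{bern} applies to this sum too.
\end{proof}

In a \emph{selection round}, each of a set of tasks makes $\log^2\D$ independent proposals from its own distribution. Suppose that, for each task, wvhp the proposals of the other tasks conflict with at most half of this distribution. Then wvhp the task has a proposal which conflicts with none of them. We accept one such proposal for every task.

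\subsection{Flows and matchings}
The next two facts follow from the max-flow min-cut theorem and from the theorems of Hall and of Mendelsohn and Dulmage, respectively (see~\cite{Sch}).

\begin{fact}\label{gale}
Let $g$ be a function on the vertices of a graph with edge capacities. Suppose that, for every vertex set $U$, $|g(U)|$ exceeds the capacity of the edges leaving $U$ by at most $\rho|U|$. Then there is a flow within the capacities whose net outflow at each vertex $v$ is $g(v)\pm\rho$.
\end{fact}

\begin{fact}\label{hall}
Let $X$ be a set of vertices in a bipartite multigraph and let $d>0$. If each vertex in $X$ has degree at least $d$ and every vertex sends at most $d$ edges to $X$, then some matching covers $X$.
\end{fact}

\subsection{Kempe changes}
Fix a properly edge-coloured graph, a set $C$ of colours and a family $\mathcal A$ of disjoint vertex sets. The colouring is \emph{balanced} if, for all $A\in\mathcal A$ and $a,b\in C$, the numbers of vertices of $A$ which miss $a$ and which miss $b$ differ by at most $2$.

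Given $a$ and $b$, consider the non-trivial path components formed by these two colours. Each end of such a path misses exactly one of $a,b$. Within each $A$, tie ends which miss different colours together in pairs for as long as possible. This joins the paths into \emph{trains}, each with at most two untied ends. Exchanging $a$ and $b$ on a whole train affects the above numbers only through its untied ends.

\begin{lemma}\label{equalize}
The colouring can be made balanced by exchanging colours of $C$ along paths.
\end{lemma}
\begin{proof}
If the numbers for $a$ and $b$ differ by at least $3$ in $A$, exchange these colours on a train with an untied end in $A$. The absolute difference decreases in $A$ and increases in no other set. So the sum of the squares of all the numbers decreases.
\end{proof}

When two colours are exchanged on a path, we regard the holes at its ends as keeping their identity and changing their colour.

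\begin{lemma}\label{scatter}
Suppose that $|C|=2^\ell\le\D$ and that the colouring is balanced. Let $\mathcal H$ be a family of sets of holes, with colours in $C$ and at vertices outside $\bigcup\mathcal A$. Suppose that each set has size $\D^{O(1)}$ and each hole lies in $\D^{O(1)}$ sets. Then the edges with colours in $C$ can be recoloured so that the colouring is still proper and balanced, and each $H\in\mathcal H$ contains $(\sqrt{|H|/|C|}\pm O(\log\D))^2$ holes of each colour in $C$.
\end{lemma}
\begin{proof}
Identify $C$ with $\{0,1\}^\ell$. In step $i$, pair the colours which differ only in coordinate $i$. For each pair, exchange the two colours on each train independently with probability $1/2$. At a vertex missing both colours, exchange the two holes with probability $1/2$. In each $A$ the two new numbers lie between the two old ones, so the colouring stays balanced.

Each coin affects at most two holes at vertices outside $\bigcup\mathcal A$. So if $x$ holes of $H$ have colours with a given prefix of length $i-1$, then wvhp $x/2\pm\sqrt x\log\D$ of them receive each of its two extensions. Thus $\sqrt x$ is replaced by $\sqrt{x/2}\pm O(\log\D)$. Later steps preserve the first $i$ coordinates, and the errors form a geometric series.
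\end{proof}

\subsection{Colouring almost complete graphs}
We need three known results. H\"aggkvist and Janssen~\cite{HJ} proved that the edges of $K_n$ can be properly coloured from any lists of size $n$. Haxell~\cite{Hax} proved that in a graph of maximum degree at most $d$, any disjoint vertex sets of size at least $2d$ have an independent transversal. Barber, K\"uhn, Lo, Osthus and Taylor~\cite{BKLOT} proved the following for large $n$. A tripartite graph with classes of size $n$ decomposes into triangles if each vertex has the same number of neighbours in the two other classes, and this number is at least $0.97n$.

\begin{lemma}\label{complete}
Let $1/n\ll\zeta\ll1$. Let $J$ be a graph and let $V_1,\dots,V_n\subseteq V(J)$ each omit at most $\zeta n$ vertices. Suppose that each vertex $v$ lies in exactly $d_J(v)\ge(1-\zeta)n$ of these sets, and that one of the following holds:
\begin{itemize}
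\item[(i)] $J$ is bipartite with classes of size $(1\pm\zeta)n$, and each $V_a$ has equally many vertices in both classes;
\item[(ii)] $|V(J)|=(1\pm\zeta)n$ and each $|V_a|$ is even.
\end{itemize}
Then $J$ has a proper edge colouring in which each colour $a$ covers exactly $V_a$.
\end{lemma}
\begin{proof}
(i) Add the colours as a third class, joining $a$ to $V_a$. We need a triangle decomposition. The neighbourhood of any vertex induces an almost complete balanced bipartite graph, so it has a perfect matching. We may therefore remove this vertex together with triangles covering its edges. After $O(\zeta n)$ such steps the classes have equal size, and~\cite{BKLOT} applies.

(ii) Choose $\zeta\ll\zeta_1\ll\zeta_2\ll1$. Split $V(J)$ into halves $A,B$, and call the edges within a half \emph{inside edges}. Colour $a$ will only be used within $V_a$. By~\cite{HJ}, we can colour all inside edges with $(1/2+3\zeta)n$ colours. By counting edges, all but $\zeta_1n$ of these colours miss at most $\zeta_1n$ vertices. Keep $(1/2-\zeta_2)n$ such colours and erase the others. Each vertex now lies on $(\zeta_2\pm O(\zeta))n$ uncoloured inside edges and misses $O(\zeta n)$ kept colours.

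For each kept colour $a$, pair up the uncovered vertices of $V_a$. Join each pair in turn by an augmenting path of length three or five, which alternates between uncoloured $AB$-edges and inside edges of colour $a$, and augment. As internal vertices we avoid those which have already been internal $\zeta_2n$ times. There are $O(\zeta_1n/\zeta_2)$ of them. Each vertex always has uncoloured edges to all but $O(\zeta_2n)$ vertices of the other half, so the paths exist.

The uncoloured inside edges now have maximum degree $O(\zeta_2n)$, and their numbers $e_A,e_B$ in the two halves are $\Theta(\zeta_2n^2)$. For each remaining colour $a$, let $f_a:=(|V_a\cap A|-|V_a\cap B|)/2$. This is an integer of size $O(\zeta n)$, and counting degrees gives $\sum f_a=e_A-e_B$. Choose non-negative integers $i_a,j_a=O(\zeta_2n)$ with $i_a-j_a=f_a$ and $\sum i_a=e_A$. We give colour $a$ to exactly $i_a$ of the $e_A$ edges, as follows. Suppose that $e$ is uncoloured and $a$ is below its quota. All but $O(\zeta_2^2n^2)$ of the $e_A$ edges can take colour $a$, and are either uncoloured or have a colour which $e$ can take. Give $a$ to one of them, and pass its old colour (if any) to $e$. Repeat this, and treat $B$ in the same way. The uncoloured $AB$-edges and the remaining colours now satisfy (i), with $O(\zeta_2)$ in place of $\zeta$.
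\end{proof}

\section{The reserve and the first colouring}\label{start}
Let $F$ be a maximal matching of outer edges within $T$, subject to each spot meeting at most $\tau\D$ of its edges. A spot which attains this bound is \emph{saturated}. We will make all saturated spots rich. Then (O4) holds with $T_1:=V(F)$.

Choose $r_0\in[\D^{1/10},2\D^{1/10}]$ so that $\D/r_0$ is a power of two, and choose a power of two $k\in[8r_0,16r_0]$. Put
\[
r_2:=\lceil\D^{1/5}\rceil,\qquad r:=k-4+r_2,\qquad s:=\D+1-r.
\]
We divide the $\D+2$ colours into $s$ \emph{main} colours and $r+1$ \emph{reserve} colours.

\subsection{The reserve}
\begin{lemma}\label{reserve}
There are edge-disjoint subgraphs $R_1,R_2$ of $G-F$, a subgraph $R_0\subseteq R_1$, and a set $V_0$ with $O(\delta\D)$ vertices in each neighbourhood and each side, such that the following hold.
\begin{itemize}
\item[(R1)] All degrees in $R_0$ are $(1\pm O(\eta))r_0$. There is a symmetric stochastic matrix $Q$ with entries $O(\eta)$, supported on $R_0$ and the diagonal, such that $\|Q-P\|=O(\eta)$ in operator norm.
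\item[(R2)] $R_2$ is bipartite. Each vertex has degree $r_2$ in $R_2$ and degree $r$ in $R_1\cup R_2$, except that on $V_0$ these degrees may be smaller by one.
\item[(R3)] Each vertex of $W$ has $O(\delta r_2)$ $R_2$-neighbours in $V_0$. Each $v\in T$ lies on $O(1+e_vr_2/\D)$ outer edges of $R_2$ and on at most $k/2$ outer edges of $R_1$.
\end{itemize}
\end{lemma}
\begin{proof}
Kyng, Luh and Song~\cite{KLS} proved that any vectors $x_i$ have signs with $\|\sum\pm x_ix_i^T\|\le4\|\sum(x_ix_i^T)^2\|^{1/2}$. Let $B_\pm:=\D(I\pm P)+\sqrt\D I$. Since $P^j(v,v)\le1/\D$ for $j\ge1$, the Neumann series shows that the diagonal entries of $B_\pm^{-1}$ are at most $2/\D$. To each edge $e=uv$ of $G-F$ assign
\[
x_e:=B_+^{-1/2}(\one_u+\one_v)\oplus B_-^{-1/2}(\one_u-\one_v).
\]
Then $\|x_e\|_2^2=O(1/\D)$ and $\|\sum x_ex_e^T\|\le2$. Apply~\cite{KLS} repeatedly, each time keeping the positive edges. In step $i$, the sum of $2^ix_ex_e^T$ over the kept edges changes by $O(\sqrt{2^i/\D})$. Let $p:=r_0/\D$, and let $R_0$ be the graph left after $\log_2(1/p)$ steps. For both signs and all $y\in\mathbb R^V$ we obtain
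\[
\sum_{uv\in R_0}(y_u\pm y_v)^2=p\sum_{uv\in G}(y_u\pm y_v)^2+O(\eta p)\,y^TB_\pm y .
\]
This gives (R1): divide the adjacency matrix of $R_0$ by its maximum degree and fill up the diagonal. Taking $y=\one_Z\mp\one_Y$ also shows that at most $2p(\D\partial(U)+\sqrt\D|U|)$ lifted edges of $R_0$ leave any $U\subseteq\tV$.

Orient $R_0$, and view an arc $uv$ as a unit flow from $(u,0)$ to $(v,1)$. By Fact~\ref{gale}, there are weights in $[-2p,2p]$ on the ordered edges of $G$ whose out- and in-sums agree with the out- and indegrees of $R_0$ up to $2p\sqrt\D$. Subtract these weights from $(k-4)/(2\D)$. We obtain weights $w(u,v)\in[p,10p]$ which, together with $R_0$, have all out- and in-sums equal to $(k-4)/2\pm2p\sqrt\D$.

Choose a random bipartition of $V$ and disjoint random sets $V_1,V_2,V_3$, each of density $\delta$. Let $V_0$ be their union. Give each edge $uv$ outside $R_0\cup F$ one of three roles at random. It becomes the arc $uv$ with weight $3w(u,v)$, or the arc $vu$ with weight $3w(v,u)$, or a candidate for $R_2$. A candidate has weight $6r_2/\D$ if it crosses the bipartition and is dropped otherwise.

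We now have two weighted bipartite graphs: one between tails and heads of arcs, and one formed by the candidates. Each node has an integer target, namely $(k-4)/2$ minus its out- or indegree in $R_0$ in the first graph, and $r_2$ in the second. Call the tails in $V_1$, the heads in $V_2$ and the nodes of the second graph in $V_3$ \emph{flexible}. Wvhp each node has weight within $\D^{-1/4}$ of its target and has $\Theta(\delta\D)$ flexible neighbours.

Correct each non-flexible node by spreading its error evenly over its edges to flexible nodes. This changes the weights of flexible nodes by $o(1)$. Then subtract a small constant times $1/(\delta\D)$ from each edge between flexible nodes. Their weights are now below their targets by less than one. By the integrality of flows, we can round the edge weights to $0$ or $1$ so that the weight of each node, and of one prescribed set of edges at it, is rounded up or down. We prescribe the edges to $V_0$ at vertices of $W$, and the outer edges at vertices of $T$. Let $R_1$ consist of $R_0$ and the chosen arcs, and $R_2$ of the chosen candidates.
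\end{proof}

\subsection{The first colouring}
The interior edges will receive their final colours only in Section~\ref{spots}. Until then we may use several copies of them.

\begin{lemma}\label{first}
There is a multigraph $G^*$ on $V$ with a proper edge colouring $\phi$ in the main colours such that the following hold. The outer edges of $G^*$ are those of $G-R_1-R_2$, except for a matching. Its other edges are interior edges of $G$, each taken at most four times. Moreover:
\begin{itemize}
\item[(I1)] Each vertex of $W$ has at most one hole, and each vertex of $W\setminus V_0$ has exactly one. Each vertex has at most $\log^3\D$ holes, and each neighbourhood contains at most $\log^3\D$ holes of any one colour.
\item[(I2)] $\alpha_a(A)\le b(A)/s+4$ for all sides $A$ and main colours $a$.
\item[(I3)] At each spot, the defects of the main colours lie in $[-6,6]$, and their positive parts and their negative parts each sum to at most $(1+o(1))\D$. At a bipartite spot their sum is $|A|-|A'|+O(\delta\D)$. At a saturated spot at least $\tau\D$ of them are non-zero.
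\end{itemize}
\end{lemma}
\begin{proof}
Consider the outer edges of $G-R_1-R_2-F$. Vertices of $W$ have degree $s-1$ or $s$, the latter only in $V_0$. Delete a maximal matching on the vertices of degree $s$. The remaining vertices of degree $s$ are independent, so $s$ colours suffice by Fournier's form of Vizing's theorem~\cite{Fou}. Make the colouring balanced on the sides by Lemma~\ref{equalize}. Then apply Lemma~\ref{scatter} to the holes in the sets $N(y)\cap W$, once for the first $2^\ell$ colours and once for the last $2^\ell$ colours, where $s/2<2^\ell\le s$. Each such set now contains $O(\log^2\D)$ holes of each colour.

The defects at a bipartite spot lie in an interval of length $4$, and by counting degrees their mean is $O(\tau)$. So they lie in $[-4,4]$. A variable with mean $0$ and values in $[-x,4-x]$ has expected positive part at most $x(4-x)/4\le1$. This gives the bounds on the positive and negative parts.

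Now colour $F$ greedily, with distinct colours at each spot. At any spot which had fewer than $\D/10$ non-zero defects before this step, use only colours of defect zero. Fewer than $\D/4$ colours are excluded for each edge. This gives (I2) and (I3), where the sum of the defects follows from (R2).

Finally, for each spot and main colour $a$, consider the vertices which miss $a$. Choose $|d_a|$ of them at random to remain holes, on the side which has more of them. (Choose one from each of $|d_a|$ equal parts.) Then (I1) holds wvhp. For each colour in turn, cover the others by a matching of interior edges which have been used at most three times so far. Such a matching exists by Hall's or Dirac's theorem, as the relevant minimum degree is at least $0.7\D$.
\end{proof}

In any such colouring, $d_a$ is the number of holes of colour $a$ in $A$ minus the number in $A'$, or the parity of their number if the spot is complete.

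\section{Colouring the vertices outside the spots}\label{plan}
In this section we colour $W$ with main colours. This creates further holes, which we call \emph{loose}. They will be cancelled or moved in Section~\ref{move}.

\subsection{Operations}
Let $v_a$ be the neighbour of $v$ along its edge of colour $a$ in $\phi$, and put $v_a:=v$ if there is none. Let $M_a$ be the matrix of the involution $v\mapsto v_a$. This notation always refers to $\phi$. A vertex of $W$ which has a hole of colour $a$ in $\phi$ is a \emph{token of colour $a$}. There are two basic moves.
\begin{itemize}
\item To \emph{cut} $(v,a)$, uncolour $vv_a$ and give the vertex $v$ colour $a$. This \emph{touches} $vv_a$ and creates the loose hole $(v_a,a)$.
\item To \emph{push} a token $u$ of colour $a$ along an edge $uy$ of colour $b$, recolour $uy$ with $a$ and uncolour $yy_a$. This touches $uy$ and $yy_a$, and creates the loose holes $(y_a,a)$, $(u,b)$ and $(y,b)$. Afterwards $u$ is no longer a token.
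\end{itemize}
We plan to cancel two loose holes of the same colour by joining them by a walk of odd length, called a \emph{link}. The holes $(u,b)$ and $(y,b)$ of a push are linked by the edge $uy$. A loose hole without a link is \emph{single}. There are five types of \emph{operation}.
\begin{itemize}
\item[(T1)] Cut $(v,a)$. The hole $(v_a,a)$ is single.
\item[(T2)] Push $u$ along $uy$. The hole $(y_a,a)$ is single.
\item[(T3)] Given a walk $uyxx'y'u'$ in $G$ between distinct tokens of colour $a$, push $u$ along $uy$ and $u'$ along $u'y'$. The link is $y_ayxx'y'y'_a$.
\item[(T4)] Given a walk $uyz$ from a token of colour $a$, push $u$ along $uy$ and cut $(z,a)$. The link is $y_ayzz_a$.
\item[(T5)] Given a walk $vxyz$ and a colour $a$, cut $(v,a)$ and $(z,a)$. The link is $v_avxyzz_a$.
\end{itemize}
The edges of a link other than the first and last are its \emph{middle edges}. We obey the following rules. Only edges of $G^*$ are touched, each at most once. No token is pushed twice and no vertex is coloured twice. Two vertices get different colours if they are adjacent or big for the same side. An operation is \emph{valid} if it can be performed within these rules, and two valid operations \emph{conflict} if they cannot both be performed. A trial which produces an invalid operation proposes nothing.

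We perform at most $\delta^{-2}$ rounds. In selection rounds we discard the links and regard all new holes as single. Every round will have the following property.
\begin{itemize}
\item[($*$)] In expectation, each edge of $G^*$ is touched by at most $\delta^{-4}/\D$ proposals. For each colour $a$, each edge of $G$ occurs in expectation at most $\delta^{-4}/\D^2$ times as a middle edge of a proposed link of colour $a$.
\end{itemize}

\subsection{The effect of one round}
A \emph{double step} in colour $a$ is a random step according to $Q$, followed by the step $v\mapsto v_a$. By (R1), every probability vector $\mu$ satisfies $\|\mu Q\|_2\le\D^{-1/2}+O(\eta)\|\mu\|_2$. So the rows and columns of $(QM_a)^{10}$ have norm $O(\D^{-1/2})$, and therefore
\begin{equation}\label{spread}
\text{all entries of }(QM_a)^{20}\text{ are }O(1/\D).
\end{equation}
The \emph{walk} of a loose hole $(w,a)$ consists of $40$ double steps from $w$, and its \emph{cloud} is the distribution of the endpoint. Single holes and the first ends of links are \emph{sources}, and their walks are lifted to start and end in $V\times\{0\}$. The second ends of links are \emph{sinks}, and their walks start and end in $V\times\{1\}$. A function $g$ on $\tV$ is \emph{$a$-routable} if
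\[
|g(U)|=\tO(1/\D)\bigl(\partial_P(U)+\partial_Q(U)+\partial_{M_a}(U)\bigr)\qquad\text{for all }U\subseteq\tV.
\]

We will show that the clouds at the two ends of the links cancel, up to a routable function and a small error. For this we need a sparse smoothing matrix. Put $t:=\delta^{-13}$.

\begin{lemma}\label{smooth}
There is a stochastic matrix $\Lambda$ on $\tV$, with $\D^{O(1)}$ non-zero entries in each row and column, such that:
\begin{itemize}
\item[(i)] each column $\psi$ satisfies $\|\psi\|_1\le2$, $\|\psi\|_\infty=O(1/\D)$ and $\cE_P(\psi)=O(1/(t\D))$;
\item[(ii)] $|g(U)-(g\Lambda)(U)|=O(t)\|g\|_\infty\partial(U)$ for all $g$ and $U$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $L$ be the matrix of the lifted random walk on $G$ which stays put with probability $1/2$. The entries of $L^t$ are at most $2/\D$. The eigenvalues $x$ of $L$ lie in $[0,1]$ and satisfy $(1-x)x^t\le1/t$. So the column of $L^t$ indexed by $z$ has $\cE_P\le2L^t(z,z)/t\le4/(t\D)$.

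Sample $\D^{10}$ walks of length $t$ from each vertex, and let $\Lambda$ record the empirical distributions of their ends. By Theorem~\ref{bern}, each of the following fails with probability at most $e^{-\D}$. A given column of $\Lambda$ has sum at most $2$, and is within Euclidean distance $\D^{-2}$ of that of $L^t$. A given lifted edge is traversed $O(t\D^9)$ times. Each event depends on $\D^{O(t)}$ others, so the local lemma applies. These properties give (i) and (ii).
\end{proof}

In the next lemma, $x\approx y$ means that $|x-y|=\tO(\partial(U))+O(\delta^4|U|)$.

\begin{lemma}\label{round}
In a round which satisfies $(*)$, the following are implied by local properties which hold wvhp.
\begin{itemize}
\item[(B1)] Each vertex meets $\tO(1)$ touched edges, and the walks of the new loose holes visit it $\tO(1)$ times in expectation. Within any one colour, the same bounds hold for each neighbourhood and each side. After $20$ or more double steps, the walks of any one colour put mass $\tO(1/\D)$ on each vertex.
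\item[(B2)] Let $g_a$ be the sum of the clouds of the new linked sources of colour $a$, minus those of the new sinks of colour $a$. There are functions $f_a=\tO(1/\D)$ with $\sum_a|f_a|\le\delta^4$ pointwise such that $g_a-f_a$ is $a$-routable.
\item[(B3)] Consider a proposal round and any $U\subseteq\tV$. The numbers of tokens which (T3) removes from $Z$ and from $Y$ agree up to $\approx$. So do the numbers of accepted operations (T4) with $u\in Z$ and with $z\in Z$. The mass which the clouds of the new single holes put on $Z$ is, up to $\approx$, the number of accepted operations (T1) with $v\in Y$ plus the number of accepted operations (T2) with $u\in Z$.
\item[(B4)] In a selection round in which the vertices of each neighbourhood make at most $\delta\D$ proposals, this mass is $\tO(\partial(U))+O(\delta|U|)$.
\end{itemize}
\end{lemma}
\begin{proof}
By $(*)$, each loose hole is proposed $O(\delta^{-4}/\D)$ times in expectation. As $Q$ and $M_a$ are doubly stochastic, (B1) follows from Theorem~\ref{bern} and~\eqref{spread}, even when all proposals are counted.

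To prove (B2), lift each link and extend it at both ends by the walks of its holes. Its contribution $\xi$ to $g_a$ is the distribution of the first vertex of this extended walk minus that of the last. By $(*)$, the extended walks of all proposals of colour $a$ make a step from $u$ to $v$ at most
\begin{equation}\label{intensity}
O(\delta^{-4}/\D)\,(P+Q+M_a)(u,v)
\end{equation}
times in expectation. Expose the trials in order, and let $\bar g_a$ be the sum of the conditional expectations of their contributions to $g_a$. This is a combination of the functions $\xi$, with non-negative coefficients bounded by the probabilities of proposal. So $\bar g_a=\tO(1/\D)$, and $\bar g_a$ is $a$-routable by~\eqref{intensity}.

Put $f_a:=(g_a-\bar g_a)\Lambda$. By (B1) and Lemma~\ref{smooth}, $f_a=\tO(1/\D)$ and $g_a-f_a$ is $a$-routable. Fix $z\in\tV$, and let $\psi$ be the corresponding column of $\Lambda$. We apply Theorem~\ref{bern} to the vector $(f_a(z))_a$. Each trial contributes at most three entries $\langle\xi,\psi\rangle=O(1/\D)$. The extended walks have bounded length. So by the Cauchy--Schwarz inequality and~\eqref{intensity}, the conditional second moments sum to at most
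\[
O(\delta^{-4}/\D)\sum_a\bigl(\cE_P(\psi)+\cE_Q(\psi)+\cE_{M_a}(\psi)\bigr)
=O(\delta^{-4})\bigl(\cE_P(\psi)+\eta\|\psi\|_2^2\bigr)=O(\delta^9/\D).
\]
Here we used (R1), (I1) and the fact that $G^*$ has multiplicity at most four. So wvhp $(f_a(z))_a$ has Euclidean norm $O(\delta^{9/2}\D^{-1/2}\log\D)$. Hence $\sum_a|f_a(z)|\le\delta^4$.

Each comparison in (B3) concerns two positions on a lifted walk of bounded length which belongs to the operation. For a single hole, this walk starts at $(v,1)$ or $(u,0)$ and continues with the walk of the hole. First replace each count by the sum of its conditional expectations. The two sums differ by at most the expected number of steps, over all proposals and colours, which enter or leave $U$. By $(*)$ this is $\tO(\partial(U)+\eta|U|)$.

It remains to compare each count with its conditional expectations. Let $h$ be the function on $V$ which counts the given position, and let $\bar h$ be the sum of its conditional expectations. Both are $\tO(1)$. By Theorem~\ref{bern}, wvhp $|Ph-P\bar h|\le\D^{-1/3}$ at any given vertex. So $h(Z)\approx\bar h(Z)$ and $h(Y)\approx\bar h(Y)$ by~\eqref{shift}. This proves (B3). The same argument, applied to all proposals, gives (B4).
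\end{proof}

We require these properties in every round, in addition to those listed below.

\subsection{The rounds}
In each step, $(*)$ follows directly from (I1) and the stated probabilities.

\smallskip\noindent\emph{Step 1: Cancelling tokens.}
For a current token $u$, let $\rho(u)$ be $\D^{-4}$ times the number of walks as in (T3) which start at $u$ and for which each of the two pushes is valid on its own. Then $\rho(u)\le\log^3\D$, and $\rho(u)$ never increases. Walks whose two pushes touch a common edge contribute only $\tO(1/\D)$ to it.

Let $\theta:=1/(10\log^3\D)$. In a proposal round, propose each valid operation (T3) with probability $\theta\D^{-4}$. Each conflicts with fewer than $1/2$ proposals in expectation. By Proposition~\ref{accept}, wvhp at least $\frac\theta2\rho(N(y))-O(\D^{2/3})$ tokens disappear from $N(y)$. So after $4/(\theta\delta)$ rounds we have
\begin{equation}\label{light}
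\rho(N(y))\le\delta\D\qquad\text{for all }y\in V.
\end{equation}
Let $X$ be the set of tokens at this point.

\smallskip\noindent\emph{Step 2: Making savings.}
Let $\gamma:=\eps^2$. We perform one proposal round with the following trials, in this order. Operations which would colour a vertex outside $W_0$ are not proposed.
\begin{itemize}
\item Colour by colour, each operation (T1) is proposed with probability $\delta/\D$.
\item Each $u\in X$ proposes (T4) along a random walk of length two.
\item With probability $\gamma$, each $v\in W_0$ proposes (T5), with a random main colour and along a random walk of length three.
\end{itemize}
Let $D$ be the set of vertices coloured by (T4), and $D'$ the set of first vertices $v$ of the accepted operations (T5). We claim that the following hold wvhp at each vertex $y$.
\begin{itemize}
\item[(C1)] At least $\D/3$ neighbours of $y$ are uncoloured.
\item[(C2)] $P\one_D\ge0.6\,P(\one_{W_0}\cdot P^2\one_X)-O(\delta)$.
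\item[(C3)] $P\one_{D'}\ge\gamma P\bigl(\one_{W_0}\cdot(\eps/2-P^3\one_{V\setminus W_0}-2(P^2+P^3+P^5+P^6)\one_X)\bigr)-\delta$.
\item[(C4)] If $y\in W$, then the number of colours on the vertices of $N(y)$ plus the number of uncoloured vertices in $N(y)\cap W_0$ is at most $(1-\delta^3)\D$.
\end{itemize}

A vertex $z\in W_0$ receives $x-\tO(r/\D)$ proposals (T4) in expectation, where $x=(P^2\one_X)(z)\le1$. So it receives at least one with probability $1-e^{-x}\pm\tO(r/\D)$, and $0.6x\le1-e^{-x}\le0.64$. The number of vertices in $N(y)$ which receive one is concentrated, by Theorem~\ref{bern} applied to its exposure martingale. This gives (C1). Now consider the proposals (T4) with $z\in N(y)$, and their conflicts other than those with another proposal (T4) at the same $z$. In expectation, $O(\delta\D)$ are with proposals (T1), and $\tO(1)$ are due to a touched edge. Those due to adjacent vertices of the same colour number at most $\sum_uP^2(u,N(y))\rho(u)\le\delta\D$, by~\eqref{light}. Proposition~\ref{accept} now gives (C2).

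By (S3), the walk of a trial (T5) at $v$ ends in $W_0\setminus N(v)$ with probability at least $\eps-(P^3\one_{V\setminus W_0})(v)$. The probability that the operation is invalid for another reason is $\tO(1/\D)$. Averaged over the walk and the colour, its expected number of conflicts is at most $2((P^2+P^3+P^5+P^6)\one_X)(v)+O(\gamma)$. The four terms count proposals (T4) at $v$, next to $v$, at $z$ and next to $z$. This gives (C3).

For (C4), we may assume that $|N(y)\setminus W_0|<\delta^3\D$. By (S3), $N(y)$ contains at least $\eps\D^2/5$ non-adjacent pairs. Expose the trials (T1) colour by colour. Wvhp at most $2\delta\D$ vertices of $N(y)$ ever make such a proposal. While this bound holds, the next colour is accepted at two vertices of $N(y)$ with probability $\Omega(\eps\delta^2)$. So wvhp $\Omega(\eps\delta^2\D)\ge\delta^3\D$ colours are repeated in $N(y)$, as required.

\smallskip\noindent\emph{Step 3: The remaining tokens.}
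In a proposal round, each remaining token proposes a uniformly random valid operation (T2). Each has $\tO(1/\D)$ conflicts in expectation, so $O(\D^{2/3})$ tokens remain in each neighbourhood. We push these in a selection round. This is possible because, by (B1) for all proposals, wvhp only $\tO(1)$ choices of a token are blocked.

\smallskip\noindent\emph{Step 4: The remaining vertices.}
We first colour $W_0$. A colour $a$ is \emph{available} at $v$ if the cut $(v,a)$ is valid. The quantity in (C4) does not increase while we colour $W_0$. So by (B1), the number of available colours at $v$ always exceeds the number of its uncoloured neighbours in $W_0$ by at least $\delta^3\D/2$.

Let $p:=1/\log\D$. In a proposal round, each uncoloured $v\in W_0$ proposes, with probability $p$, to cut a uniformly random available colour. Such a proposal has at most $p$ conflicts on average. We perform $j_0=O(\log\D\log\log\D)$ rounds, where $(1-p)^{j_0}=\delta^5$. Proposition~\ref{accept} lets us track the uncoloured weight of a weighted subset of $W_0$ of total weight $O(\D)$. In each round it is multiplied by a factor between $1-p$ and $1-p+p^2$, up to an additive $O(\D^{2/3})$. So $O(\delta^5\D)$ uncoloured vertices of $W_0$ remain in each neighbourhood, and we colour them in a selection round.

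We then colour the big vertices in the same way. Each has at least $\tau\D$ neighbours in $T$, and has to differ from only $O(\lambda^{-5}\D)$ vertices besides its neighbours. So it always has $\tau\D/2$ more available colours than there are uncoloured vertices of $W$ from which it has to differ.

\smallskip
Let us check that we can also ensure (O2). Fix $A$ and $a$. Give each vertex of $W$ which is not big for $A$ the weight $|N(v)\cap A|/\D\le\tau$. The total weight is $O(\lambda^{-9}\D)$. We bound the expected weight of the vertices for which $a$ is proposed in a round.
\begin{itemize}
\item In Step 2 it is $O(\lambda^{-9}\log^3\D)$, by (I1).
\item Consider round $j\le j_0$ for $W_0$. By tracking, the uncoloured weight in $W_0$ is $O((1-p)^j\lambda^{-9}\D)$. By (C1) and tracking, each vertex has $\Omega((1-p)^j\D)$ uncoloured neighbours, and hence this many available colours. So the expectation is $O(\lambda^{-9})$.
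\item In the other rounds of Step 4 it is $O(\lambda^{-7}\log^2\D)$.
\end{itemize}
So wvhp each round gives colour $a$ to weight $O(\tau\log^2\D)$. Fewer than $\log^2\D$ rounds colour vertices, so the total is less than $\beta/10$.

\subsection{Counting the single holes}
Let $\sigma_a$ be the sum of the clouds of all single holes of colour $a$, and let $\sigma:=\sum_a\sigma_a$. Put $c(v):=1-\eps^3/3$ for $v\in W$ and $c(v):=\lambda^{-4}$ for $v\in T$.

\begin{lemma}\label{surplus}
$\sigma(Z)\le c(Z)+\tO(\partial(U))$ for all $U\subseteq\tV$.
\end{lemma}
\begin{proof}
Each set $(A\times\{0\})\cup(A'\times\{1\})$ spans an almost complete bipartite graph in the lift of $G$. So by adding or removing $O(\partial(U))$ vertices, we can arrange that $U$ contains or avoids each such set. This changes $\sigma(Z)$, $c(Z)$ and $\partial(U)$ by $\tO(\partial(U))$, so we may assume that it holds.

Let $\omega:=|T\cap Z|$. We write $\simeq$ and $\lesssim$ for relations which hold up to an error of $\tO(\partial(U))+O(\delta|U|+\lambda^{-7}\omega)$. By (S1), $|T\cap Y|=(1\pm O(\lambda^{-9}))\omega$. Also $|Y|\simeq|Z|$, so $|W\cap Y|\simeq|W\cap Z|$. There are $O(\lambda^{-9}\omega+\partial(U))\D$ edges between $T$ and $W\cap(Z\cup Y)$. So the number of big vertices in $Z\cup Y$ is $\simeq0$, and $\partial(U\cap(W_0\times\{0,1\}))\simeq0$. Hence~\eqref{shift} gives
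\begin{equation}\label{shift2}
h(W_0\cap Z)\simeq(Ph)(W_0\cap Y)\qquad\text{whenever }h=O(1),
\end{equation}
and likewise with $Z$ and $Y$ exchanged.

Put $n:=|W\cap Z|$ and $x:=|X\cap Z|$. Initially every vertex of $W\setminus V_0$ is a token. So (B3) for Step 1 gives $|X\cap Y|\simeq x$. Summing (C2) and (C3), and using~\eqref{shift} and~\eqref{shift2}, we obtain
\[
|D\cap Z|\gtrsim0.6x,\qquad|D\cap Y|\gtrsim0.6x,\qquad|D'\cap Y|\gtrsim\gamma(\eps n/2-8x).
\]
By (B3), the number of tokens in $Z$ which are left for Step 3 is $\simeq x-|D\cap Z|$. The vertices coloured by (T1) lie in $W\setminus(D\cup D')$. So (B3) and (B4) give
\[
\sigma(Z)\lesssim0.4x+n-0.6x-\gamma(\eps n/2-8x)\le(1-\eps^3/2)n.
\]
Since $|U|\le2(n+\omega)+\partial(U)$, the lemma follows.
\end{proof}

\section{Moving the holes}\label{move}

\subsection{From flows to alternating paths}
A \emph{path of colour $a$} starts at a loose hole of colour $a$. It alternates between edges of $R_0$ and untouched edges of colour $a$, beginning with the former. It either joins a source to a sink and ends with an edge of $R_0$, or it has even length (possibly zero) and a \emph{free end}. Switching along the path cancels its two holes in the first case, and moves its hole to the free end in the second.

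\begin{lemma}\label{fractional}
There is a non-negative weighting of paths of length $\tO(1)$ such that:
\begin{itemize}
\item[(i)] the paths belonging to each loose hole have total weight $1$;
\item[(ii)] the free ends at each vertex $v$ have total weight at most $c(v)+O(\delta)$;
\item[(iii)] each edge of $R_0$ or $G^*$ carries weight $\tO(\eta)$, and each path of length zero has weight $\tO(\eta)$;
\item[(iv)] each vertex meets weight $\tO(1)$, and each side meets weight $\tO(1)$ in each colour.
\end{itemize}
\end{lemma}
\begin{proof}
\emph{Flows.} By Lemma~\ref{surplus} and the max-flow min-cut theorem, we can move the excess of $\sigma$ over $c$ to places where $\sigma<c$, without exceeding $c$. This flow runs in the lift of $G$, starts and ends in $V\times\{0\}$, and is $\tO(1/\D)$ on each edge. Decompose it into paths, and divide the paths starting at $v$ among the colours in the proportions $\sigma_a(v)/\sigma(v)$. These are $\tO(1/\D)$ by (B1), since $\sigma(v)\ge\lambda^{-4}$ at such $v$. We obtain functions $0\le\sigma_a'=\tO(1/\D)$ on $V\times\{0\}$ such that $\sum_a\sigma'_a\le c$ and $\sigma_a-\sigma'_a$ is $a$-routable.

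Let $\mu_a^0$ and $\mu_a^1$ be the sums of the clouds of all sources and all sinks of colour $a$. Let $f_a$ be the sum over all rounds of the errors in (B2). Then $\mu^0_a-\mu^1_a-\sigma'_a-f_a$ is $a$-routable. Where necessary, move the positive part of $f_a$ to $V\times\{0\}$ and the negative part to $V\times\{1\}$ by one step of $P$. This is a routable change, after which $\sum_a|f_a|=O(\delta)$.

By (R1), $\partial_P(U)\le\partial_Q(U)+O(\eta|U|)$. So Fact~\ref{gale} realizes our routable function, up to $\tO(\eta/\D)$ at each vertex, by a flow with capacities $\tO(1/\D)(Q+M_a)$. Add to it the circulation which has value $hQ(u,v)$ on each \emph{$Q$-arc} $(u,0)\to(v,1)$, and value $h$ on each \emph{$a$-arc} $(v,1)\to(v_a,0)$. Here $1/\D\le h=\tO(1/\D)$ is chosen so large that the circulation dominates everything else. Any small error which has the wrong sign for its half of $\tV$ can be passed along an $a$-arc. We obtain a non-negative flow on these arcs, within a factor $2$ of the circulation, whose net outflow is
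\[
\mu^0_a-\mu^1_a-\nu^0_a+\nu^1_a .
\]
Here $\nu^i_a\ge0$ is supported on $V\times\{i\}$, and $\sum_a(\nu_a^0(v,0)+\nu_a^1(v,1))\le c(v)+O(\delta)$.

\smallskip\emph{Walks.} Start with the mass $\mu^0_a+\nu^1_a$. At each vertex, let it follow an outgoing arc or stop, in proportion to the flow on the arc and to $\mu^1_a$ and $\nu^0_a$. The resulting weighted walks use each arc at most as much as the flow does, and they stop with distribution $\mu^1_a+\nu^0_a$. Call them \emph{middle parts}. If a middle part starts in $\mu^0_a$, prefix it with the walk of a source, conditioned to end at the right vertex. If it stops in $\mu^1_a$, append the reversed walk of a sink in the same way. Now each loose hole is an end of alternating walks of total weight $1$, and the other ends are distributed as $\nu^0_a$ and $\nu^1_a$.

Let $m'_a(v)$ be the total weight of the traversals of $vv_a$ in colour $a$. Let $m_a(v)$ be $m'_a(v)+1$ if $(v,a)$ is a loose hole, and $m'_a(v)$ otherwise. By (B1) and (R1),
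\begin{equation}\label{loads}
m'_a(v)=\tO(\eta)\qquad\text{and}\qquad\sum_am_a(v)=\tO(1).
\end{equation}
The $Q$-steps between $w$ and $y$ have weight $O(Q(w,y))(m_a(w)+m_a(y))$ in colour $a$. Those which are continued by $yy_a$ have weight $O(Q(w,y))(m_a(w)+m'_a(y))$. Together with (B1), this gives (iv) and the bound on edges in (iii).

\smallskip\emph{Paths.} We shorten the walks in three ways. Each time we keep only the pieces which contain a loose hole as an end. This preserves (i), so we only have to bound the weight of the new free ends.

First, let $\ell:=h\D/\delta=\tO(1)$. If a middle part has more than $2\ell$ $a$-arcs, stop at a uniformly random one among the first $\ell$, and do the same from the other end. The new free ends have weight $O(h\D/\ell)=O(\delta)$ at each vertex.

Secondly, call a double step from $w$ through $y$ \emph{bad} if $y=w$, if $y_a=y$, or if $yy_a$ is touched. A final $Q$-step which stays put is also bad. Starting from each hole, stop just before the first bad step. For each colour, $\tO(1)$ choices of $y$ are bad for $w$. Each $y\ne w$ is bad for $\tO(1)$ colours. So by~\eqref{loads} the new free ends have weight $\tO(\eta)$ at $w$. This also bounds the paths of length zero.

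Thirdly, suppose that a piece repeats an edge of colour $a$. Starting from each hole, stop as soon as such an edge has been traversed once. The resulting pieces are paths. It suffices to show that the pieces which traverse $vv_a$ twice have weight $\tO(\eta)m_a(v)$.

The transition probabilities in a middle part, in either direction, are at most a constant times those of $Q$ and $M_a$. The total flow through each vertex is $\Theta(h)$, so every product of consecutive transition matrices has row and column sums $O(1)$. Hence such a product has entries $O(\eta)$ if it includes a $Q$-step, and by~\eqref{spread} it has entries $O(1/\D)$ if it includes $20$ double steps. The first of these bounds proves the claim, unless one traversal lies in the walk of the source and the other in the walk of the sink.

In that case fix the times of both traversals and the length of the piece; there are $\tO(1)$ choices. The weight is then $O(1/h)x_1x_2x_3$. Here $x_1,x_3\le m'_a(v)$ are the masses with which the walks of the sources and of the sinks reach the two traversals, and $x_2=O(\eta)$ is an entry of the product of the transition matrices between them. One of the three segments includes $20$ double steps, so one of the $x_i$ is $\tO(1/\D)$, by (B1) or by the above. The product of the other two is $\tO(\eta)m_a(v)$, as required.
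\end{proof}

\subsection{Choosing disjoint paths}
\begin{lemma}\label{integral}
There are a set $V^*\subseteq V$ and a family of edge-disjoint paths with the following properties. Each loose hole belongs to exactly one path, and the free ends are distinct vertices of $V^*$. The set $V^*$ has $O(\lambda^{-4}\D)$ vertices in each spot, and each vertex has at least $\eps^3r_2/5$ $R_2$-neighbours outside $V^*$. Each vertex meets $\tO(\D^{1/100})$ paths, and each side meets $\tO(\D^{1/100})$ paths of each colour.
\end{lemma}
\begin{proof}
In this proof each bad event has probability $\exp(-\D^{\Omega(1)})$ and depends on $\D^{\tO(1)}$ others, so the local lemma applies.

Let $\xi:=\D^{-1/1000}$. For each loose hole, spread an additional weight $\xi$ evenly over its paths of length two. By (B1), Lemma~\ref{fractional}(ii)--(iv) still hold. Let $\ell_0(v)$ and $\ell_1(v)$ be the weights of the free ends at $v$ which come from sources and from sinks. Independently, give each vertex $v$ type $i$ with probability $\ell_i(v)+\delta$ for $i=0,1$, and no type otherwise. Let $V^*$ be the set of vertices with a type. Delete each path whose free end does not have the corresponding type $i$, and divide the weights of the other paths with a free end $v$ by $\ell_i(v)+\delta$.

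The free ends at each vertex now have weight at most $1$. The paths from a given hole to a given free end have weight $\tO(\eta)$. So by Theorem~\ref{bern} we can ensure that each hole retains weight at least $1+3\xi/4$, and that $V^*$ has the required properties.

Let $m:=\D^{1/100}$. Propose each path independently, with probability $m$ times its weight. Two paths conflict if they share an edge, so each has $\tO(m\eta)$ conflicts in expectation. By Proposition~\ref{accept}, we can ensure that each hole belongs to at least $(1+\xi/2)m$ accepted paths. We can also ensure that at most this many accepted paths join a given hole to other holes, or have a given free end. Finally, we can ensure the last sentence of the lemma for all proposed paths.

View the accepted paths as edges of a bipartite multigraph. One class consists of the sources and the vertices of type $1$, and the other of the sinks and the vertices of type $0$. By Fact~\ref{hall}, some matching covers all loose holes.
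\end{proof}

Two chosen paths of the same colour are vertex-disjoint, as they share no hole and no edge of that colour. Switch along all the paths, and then discard the interior edges. Every vertex of $W$ misses its own colour. It misses at most one other main colour, and none if it lies outside $V^*$. The holes in $T$ before the interior edges were discarded are those of $\phi$, together with at most one at each vertex of $V^*$. So at each spot the defects of the main colours differ from those in (I3) by $O(\lambda^{-4}\D)$ in total.

\subsection{Colouring the reserve}
\begin{proof}[Proof of Lemma~\ref{outer}]
The uncoloured outer edges consist of the outer edges of $R_2$ and a further graph $R'$. A vertex of $W$ which misses $j$ main colours lies on $\D-s+j=r-1+j$ uncoloured edges, and $j\le2$. For $v\in W$, let $q(v):=d_{R_2}(v)-(r_2-3)\in\{2,3\}$. Then $d_{R'}(v)\le k-q(v)$, and the inequality is strict if $v\notin V^*$. Vertices of $T$ have degree at most $k-4$ in $R'$, by (R3), (B1) and Lemma~\ref{integral}.

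By Vizing's theorem, $R'$ can be coloured with $k$ reserve colours. Consider the holes of this colouring. At each $v\in W$, mark $q(v)$ holes as \emph{compulsory}, and mark one further hole if $v\notin V^*$. At each vertex of $T$ mark four holes, none of them compulsory. Number the marked holes at each vertex by distinct elements of $\{1,2,3,4\}$.

Give each end of each outer edge of $R_2$ a random number in $\{1,2,3,4\}$. Let the edge join the marked holes with these numbers, if both exist. By (R2), (R3) and Lemma~\ref{integral}, we can ensure that each compulsory hole has at least $(3+\eps^3/6)r_2/16$ neighbours, while each marked hole has at most $(3+\delta)r_2/16$ compulsory neighbours.

Apply Lemma~\ref{scatter} to $R'$ and to these two kinds of neighbourhoods, with $\mathcal A=\emptyset$. Then keep only the edges which join holes of the same colour. Since $r_2/k=\Omega(\D^{1/10})$, both bounds are divided by $k$, up to a factor $1\pm\delta$. So by Fact~\ref{hall}, some matching covers all compulsory holes. Give each of its edges the colour of its two holes. The outer edges which are still uncoloured form a bipartite graph of maximum degree at most $r_2-3$. By K\"onig's theorem, we can colour them with the remaining $r+1-k=r_2-3$ reserve colours.

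No vertex has a reserve colour. So we may use Lemma~\ref{equalize} to make the reserve colours balanced on the sides. At a side $A$, there are $O(rb(A)/\D+k\D)$ ends of edges with reserve colours, by (R3). This gives (O1) for the reserve colours. For the main colours, (O1) follows from (I2), (B1) and Lemma~\ref{integral}. Property (O2) was checked in Section~\ref{plan}.

At a bipartite spot, the defects of the reserve colours differ from each other by at most $4$. By~\eqref{sumd}, (S1) and (I3), their sum is $O(\lambda^{-4}\D)$. So at every spot their absolute values sum to $O(\lambda^{-4}\D)$. Now (I3) implies (O3). It also implies that all saturated spots are rich, which gives (O4).
\end{proof}

\section{Colouring the spots}\label{spots}
We now prove Lemma~\ref{inner}. A defect forces holes inside a spot, and we have to use at least half of these holes as vertex colours.

More precisely, a spot makes $|d_a|$ \emph{requests} for each colour $a$. In a bipartite spot they are made at $A$ if $d_a>0$, and at $A'$ if $d_a<0$. A request is \emph{granted} by giving colour $a$ to a vertex of that side, where each vertex grants at most one request. A colour is \emph{free} at $v\in T$ if it appears neither on an outer edge at $v$ nor at the other end of such an edge. We only ever use free colours. At most $4\beta\D$ colours are not free at $v$. By (S2), (O1) and (O2), each colour is initially free at $\beta\D/3$ or more vertices of each side. Within a complete spot we use distinct colours, except on the pairs chosen in Step 1.

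\subsection{Granting requests}

\noindent\emph{Step 1: Setting vertices aside.}
For a complete spot $S$, let $\bar a$ be the average number of non-neighbours which its vertices have in $S$. Then $\bar a=O(\lambda^{-9}\D)$. Include each vertex of $T$ in a set $T_0$ with probability $\log^{-3}\D$. The following hold wvhp.
\begin{itemize}
\item Each side contains at most $2\D/\log^3\D$ vertices of $T_0$, and each colour is free at $\beta\D/4$ or more of its other vertices.
\item Each $v\in T$ with $e_v\ge\D^{1/20}$ sends at least $e_v/(2\log^3\D)$ outer edges to $W\cup T_0$.
\item In each complete spot with $\bar a\ge1/20$, at least half of the non-adjacent pairs avoid $T_0$.
\end{itemize}
For the last property, note that each vertex lies in at most $3\beta\D$ such pairs. For the same reason, each complete spot contains $\lfloor20\bar a\rfloor$ disjoint non-adjacent pairs outside $T_0$. We fix such pairs. Their vertices and those of $T_0$ are not used in Steps 2, 3 and 5.

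\smallskip\noindent\emph{Step 2: Colours of big vertices.}
For each complete spot $S$ and each colour $a$ of a vertex which is big for $S$, we give colour $a$ to one vertex of $S$. We do this in a selection round. The task $(S,a)$ proposes uniformly random vertices $v\in S$ at which $a$ is free and which satisfy $e_v\le\lambda^{-3}\D$. By (S1) there are at least $\beta\D/5$ candidates. Wvhp the vertices proposed for colour $a$ send at most $\lambda^{-2}\D$ outer edges to any given side. Also, each spot contains $O(\lambda^{-7}\D\log^2\D)$ proposals. So the round succeeds.

\smallskip\noindent\emph{Step 3: Poor spots.}
Greedily grant all remaining requests of the poor spots, using vertices outside $T_1$. This is possible because each request has $\Omega(\beta\D)$ candidates and each poor spot has fewer than $\tau\D$ requests. By (O4), no outer edge joins two of the chosen vertices.

\smallskip\noindent\emph{Step 4: The set $T_0$.}
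Colour the vertices of $T_0$ which lie in complete spots in a selection round. Each proposes uniformly random free colours which are not yet used in its spot. There are at least $0.9\D$ of these, and the other tasks block $o(\D)$ of them. By (S1), wvhp the vertices of $T_0$ with a given colour send at most $\beta\D\log^3\D$ outer edges to any given side.

\smallskip\noindent\emph{Step 5: Rich spots.}
Call a request for $a$ \emph{good} if $|d_a|\le6$ and $a$ is free at all but $\D/100$ vertices of the side. By (O3) and (S1), all but $O(\lambda^{-4}\D)$ requests of a spot are good. In each side of a rich spot, select $55\%$ of the good requests. These form at least half of all requests of the spot, and there are at most $0.56\D$ of them in each side.

We grant the selected requests which are still open, one colour at a time. Each side has at least $0.3\D$ usable vertices at which the colour is free. So its at most six requests can be given disjoint sets of $\D/20$ candidates. The outer edges within $T$ have maximum degree at most $2\beta\D$, so Haxell's theorem provides the required vertices.

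\subsection{The remaining vertices}
We treat the complete spots $S$ one at a time. Give each pair from Step 1 its own new colour, free at both its vertices. Let $S'$ be the set of uncoloured vertices, so $|S'|\ge0.4\D$. Let $j:=\D+1-|S|$. Then $e_v-j$ is the number of non-neighbours of $v$ in $S$. Exactly $|S'|+j+1+\lfloor20\bar a\rfloor$ colours are unused in $S$.

We claim that the vertices of $S'$ can be given distinct unused free colours. If not, let $X'\subseteq S'$ violate Hall's condition, and let $B$ be the set of unused colours which are free nowhere in $X'$. Then
\begin{equation}\label{violator}
|X'|\ge0.3\D\qquad\text{and}\qquad|B|\ge j+2+\lfloor20\bar a\rfloor>j+1+20\bar a .
\end{equation}
The average of $e_v$ over $X'$ is at most $j+4\bar a$. We count the reasons why the pairs in $X'\times B$ are not free.

Suppose first that $j<\D^{1/20}$. By (O1), the edges of any one colour meet a proportion $\zeta=O((j+\bar a)/\D+\D^{-1/10})$ of $X'$. All other pairs are due to the colours of neighbours. So $|B|\le(j+4\bar a)/(1-\zeta)\le j+5\bar a+1$, contradicting~\eqref{violator}.

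Now suppose that $j\ge\D^{1/20}$. By Step 2, no vertex which is big for $S$ has a colour in $B$. The vertices of $T_0$ in bipartite spots are still uncoloured. So by (O1), (O2) and Step 4, the outer edges and the neighbours in $W\cup T_0$ account for a proportion $O(\beta\log^3\D)=O(\log^{-7}\D)$ of the pairs. By Step 1, the other neighbours account for at most $(1-1/(2\log^3\D))\sum_{v\in X'}e_v$ pairs. Hence $|B|\le j+4\bar a$, which again contradicts~\eqref{violator}. This proves the claim.

Next, treat the bipartite spots one at a time. Each side has at most $0.6\D$ coloured vertices. So we can choose disjoint palettes of $\D/10$ colours for the two sides, each avoiding the colours on the opposite side. Colour the remaining vertices greedily with free colours from their palettes, using each colour at most $20$ times.

\subsection{The interior edges}
\begin{proof}[Proof of Lemma~\ref{inner}]
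All vertices are now coloured, and in each spot $S$ at least half of the $d:=\sum_a|d_a|$ requests have been granted. Each vertex will miss two colours, one of which is its own. We first decide how often each colour is missing on each side.

Start with one hole for each request. For each vertex which grants no request, add two holes of its colour: one on each side if $S$ is bipartite. The number of holes is now at most $d+2(|S|-d/2)=2|S|$. By~\eqref{sumd}, we can add further such pairs, at most three of each colour, until each side $A$ has exactly $2|A|$ holes. For each colour, the difference between its numbers of holes on the two sides, or the parity of its number of holes, equals $d_a$.

Assign to each vertex a hole of its own colour. We match the remaining $|A|$ holes of a side $A$ to its vertices so that no vertex receives its own colour or the colour of one of its outer edges. Colour $a$ has $O(1+|d_a|)$ holes. So by (S1), (O1) and (O3), each vertex excludes $o(\D)$ holes and each hole is excluded by $o(\D)$ vertices. The matching therefore exists by Hall's theorem.

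Let $V_a$ be the set of vertices in $S$ which have neither an outer edge nor an assigned hole of colour $a$. Each $v\in S$ lies in exactly $\D+2-e_v-2=\D-e_v$ of these sets, which is its interior degree. Each $V_a$ omits $o(\D)$ vertices of $S$. It has equally many vertices on both sides if $S$ is bipartite, and it has even size if $S$ is complete. So Lemma~\ref{complete} colours the interior edges of $S$ in such a way that each colour $a$ covers exactly $V_a$. Doing this for every spot completes the total colouring of $G$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BKLOT} B.~Barber, D.~K\"uhn, A.~Lo, D.~Osthus and A.~Taylor, Clique decompositions of multipartite graphs and completion of Latin squares, \emph{J. Combin. Theory Ser. A} 151 (2017).
\bibitem{Beh} M.~Behzad, \emph{Graphs and their chromatic numbers}, PhD thesis, Michigan State University, 1965.
\bibitem{CFS1} G.~Chen, F.~Folz and S.~Shan, Sharp bounds for the Overfull Conjecture in graphs and multigraphs, arXiv:2611.32763.
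\bibitem{CFS2} G.~Chen, F.~Folz and S.~Shan, A proof of the Conformability Conjecture, arXiv:2612.08238.
\bibitem{III} B.~Csaba, D.~K\"uhn, A.~Lo, D.~Osthus and A.~Treglown, Proof of the $1$-factorization and Hamilton decomposition conjectures III: approximate decompositions, arXiv preprint, 2014.
\bibitem{Mem} B.~Csaba, D.~K\"uhn, A.~Lo, D.~Osthus and A.~Treglown, Proof of the $1$-factorization and Hamilton decomposition conjectures, \emph{Mem. Amer. Math. Soc.} 244 (2016), no.~1154.
\bibitem{Fou} J.-C.~Fournier, Colorations des ar\^etes d'un graphe, \emph{Cahiers Centre \'Etudes Rech. Op\'er.} 15 (1973).
\bibitem{HJ} R.~H\"aggkvist and J.~Janssen, New bounds on the list-chromatic index of the complete graph and other simple graphs, \emph{Combin. Probab. Comput.} 6 (1997).
\bibitem{HO} N.~Harvey and N.~Olver, Pipage rounding, pessimistic estimators and matrix concentration, \emph{Proc. SODA} 2014.
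\bibitem{Hax} P.~Haxell, A note on vertex list colouring, \emph{Combin. Probab. Comput.} 10 (2001).
\bibitem{HH} A.~Hilton and H.~Hind, The total chromatic number of graphs having large maximum degree, \emph{Discrete Math.} 117 (1993).
\bibitem{HW} A.~Hilton and D.~de Werra, A sufficient condition for equitable edge-colourings of simple graphs, \emph{Discrete Math.} 128 (1994).
\bibitem{KR} K.~Kilakos and B.~Reed, Fractionally colouring total graphs, \emph{Combinatorica} 13 (1993).
\bibitem{Kos} A.~Kostochka, The total chromatic number of any multigraph with maximum degree five is at most seven, \emph{Discrete Math.} 162 (1996).
\bibitem{KLS} R.~Kyng, K.~Luh and Z.~Song, Four deviations suffice for rank 1 matrices, \emph{Adv. Math.} 375 (2020).
\bibitem{MSS} A.~Marcus, D.~Spielman and N.~Srivastava, Interlacing families II: mixed characteristic polynomials and the Kadison--Singer problem, \emph{Ann. of Math.} 182 (2015).
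\bibitem{MR} M.~Molloy and B.~Reed, A bound on the total chromatic number, \emph{Combinatorica} 18 (1998).
\bibitem{book} M.~Molloy and B.~Reed, \emph{Graph Colouring and the Probabilistic Method}, Springer, 2002.
\bibitem{PR} L.~Perkovi\'c and B.~Reed, Edge coloring regular graphs of high degree, \emph{Discrete Math.} 165/166 (1997).
\bibitem{Pin} I.~Pinelis, Optimum bounds for the distributions of martingales in Banach spaces, \emph{Ann. Probab.} 22 (1994).
\bibitem{Sch} A.~Schrijver, \emph{Combinatorial Optimization}, Springer, 2003.
\bibitem{Viz} V.~G.~Vizing, Some unsolved problems in graph theory, \emph{Uspekhi Mat. Nauk} 23 (1968).
\end{thebibliography}
\end{document}
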